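\documentclass[a4paper,10pt]{article}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pf}{\operatorname{Pf}}

\title{Classification of finite time blow-up for the Novikov-Veselov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

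\begin{document}
\maketitle

\begin{abstract}
We describe the finite time singularities of the Novikov-Veselov (NV) equation, at every real energy, for smooth and mildly decaying data of any size. Blow-up takes place at finitely many points. The mass that concentrates at each point is a positive integer multiple of $-8\pi$, and the concentration is always faster than self-similar. Along a set of times of full density, the solution resolves in $L^1_{loc}$ into a final state and finitely many rescaled stationary rational lumps of the zero energy equation.

We also show that, for an open and dense subset of the data that blow up, the singularity is a single lump $-8(1+|z|^2)^{-2}$ collapsing at the scale $\sqrt{T-t}$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper is about the way in which solutions of the Novikov-Veselov equation
\begin{equation}\label{NV}
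\begin{aligned}
&\pd_t v=8(\pd^3+\db^3)v+2\pd(vw)+2\db(v\bar w)-2E(\pd w+\db\bar w),\\
&\db w=-3\pd v,\qquad v|_{t=0}=v_0,
\end{aligned}
\end{equation}
break down. Here $z=x+iy$, $\pd=\frac12(\pd_x-i\pd_y)$, $\db=\frac12(\pd_x+i\pd_y)$, the function $v$ is real, $w\in L^2$, and $E\in\R$ is the energy. We write $NV_0$ for the case $E=0$.

Let $\X$ be the Fr\'echet space of real functions on $\R^2$ whose Fourier transform is continuous and rapidly decreasing. It contains every real function all of whose derivatives are integrable, and $\X\subset H^\infty$. By \cite{A,KM,KM2,CCR}, each $v_0\in H^\infty$ has a unique maximal solution $v\in C([0,T);H^\infty)$, and $T$ is bounded below in terms of $E$ and $\|v_0\|_{H^1}$. Blow-up means $T<\infty$.

We first name the profiles that will appear.

\begin{defn}
A nonzero polynomial $P(x,y)\ge0$ is \emph{round} if its top homogeneous part is $c|z|^{2m_\infty}$ and if, at each real zero $\zeta_i$, its lowest Taylor term is $c_i|z-\zeta_i|^{2m_i}$.

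A \emph{rational profile} is a nonzero function $Q=-2\Delta\log P(0,\cdot)$, where $P(s,x,y)$ is a real polynomial, round for every $s\in\R$, such that $(-2\Delta\log P,\,24\pd^2\log P)$ solves $NV_0$ on $\{P\neq0\}$. It is a \emph{lump} if $P$ does not depend on the time $s$.
\end{defn}

The Laplacian is taken pointwise, away from the finitely many zeros. For a round $P$, the rational function $Q=-2\Delta\log P$ is $O(|z|^{-3})$ at infinity and $O(|z-\zeta_i|^{-1})$ near $\zeta_i$. Thus $Q\in L^1$, and
\begin{equation}\label{mass}
\int Q=-8\pi\Big(m_\infty-\sum_i m_i\Big).
\end{equation}
The simplest lump is $-2\Delta\log(1+|z|^2)=-8(1+|z|^2)^{-2}$.

\begin{thm}[Classification of blow-up]\label{main}
Let $E\in\R$ and $v_0\in\X$, and assume $T<\infty$. There exist points $z_1,\dots,z_J$, $J\geq1$, integers $m_1,\dots,m_J\ge1$ and a function $v^*$ with the following properties.
\begin{enumerate}
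\item \emph{Finite singular set.} As $t\uparrow T$, $v(t)\to v^*$ in every $H^k$ outside any neighborhood of $\{z_1,\dots,z_J\}$. Near $z_j$ one has $v^*=O(|z-z_j|^{-1})$.
\item \emph{Quantization.} The family $v(t)$ is bounded in $L^1_{loc}$, and as measures
\[
v(t)\rightharpoonup v^*-8\pi\sum_{j=1}^J m_j\delta_{z_j}.
\]
\item \emph{Resolution.} Every sequence $t_n\uparrow T$ has a subsequence along which
\begin{equation}\label{resolution}
v(t_n,z)-v^*(z)-\sum_{k=1}^K\frac1{\ve_{k,n}^2}Q_k\Big(\frac{z-z_{k,n}}{\ve_{k,n}}\Big)\longrightarrow0\quad\text{in }L^1_{loc}(\R^2).
\end{equation}
The $Q_k$ are rational profiles, $\ve_{k,n}\to0$, each $z_{k,n}$ tends to one of the $z_j$, and
\[
\frac{\ve_{k,n}}{\ve_{l,n}}+\frac{\ve_{l,n}}{\ve_{k,n}}+\frac{|z_{k,n}-z_{l,n}|^2}{\ve_{k,n}\ve_{l,n}}\to\infty\qquad(k\ne l).
\]
\item \emph{The profiles are lumps.} There is a set $\mathcal G\subset(0,T)$ with $|(T-h,T)\setminus\mathcal G|=o(h)$ such that all the $Q_k$ are lumps when the $t_n$ belong to $\mathcal G$.
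\item \emph{No self-similar blow-up.} If $z_{k,n}\to z_j$, then
\[
|z_{k,n}-z_j|\lesssim(T-t_n)^{\frac13},\qquad \ve_{k,n}\lesssim(T-t_n)^{\frac13+\frac1{6m_j}}.
\]
Moreover $\|v(t)\|_{L^\infty}\gtrsim(T-t)^{-\frac23-\frac1{3m_j}}$ for every $j$ and all $t$ near $T$.
\end{enumerate}
\end{thm}

There is no assumption of size, of symmetry or on the spectrum, and no a priori bound on the solution. The second result identifies the typical singularity. It also shows that the exponent of $\ve_{k,n}$ above is optimal when $m_j=1$, and that the bound on $v^*$ is attained.

\begin{thm}[Generic blow-up]\label{generic}
Let $E\in\R$, and let $\mathcal B\subset\X$ be the set of data with $T<\infty$. There is a nonempty set $\mathcal O\subset\mathcal B$, open in $\X$ and dense in $\mathcal B$, on which $J=1$ and $m_1=1$. For $v_0\in\mathcal O$ there is $c>0$ such that, near $(T,z_1)$,
\begin{equation}\label{simple}
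v(t,z)=\frac{-8c(T-t)}{\big(c(T-t)+|z-z_1|^2\big)^2}+O\Big(\frac1{|z-z_1|+\sqrt{T-t}}\Big).
\end{equation}
The final state does not belong to $L^2$. For some $\gamma\in\C$ with $\re\gamma=c/96$,
\begin{equation}\label{final}
v^*(z)=16\,\frac{\re\big(\gamma(z-z_1)^3\big)}{|z-z_1|^4}+O(1).
\end{equation}
\end{thm}

\begin{rem}
We do not decide which configurations with $m_j\ge2$ occur, nor whether the exceptional times in item 4 are really needed.
\end{rem}

\subsection{The NV equation and its singularities}

Equation \eqref{NV} goes back to Manakov \cite{Man} and to Novikov and Veselov \cite{NV}. It is the integrable flow attached to the planar Schr\"odinger operator at a fixed energy. With
\[
L=-\Delta+v-E,\qquad A=8(\pd^3+\db^3)+2(w\pd+\bar w\db),
\]
and $A^{\top}$ the formal transpose, it reads
\begin{equation}\label{triple}
\pd_tL+LA+A^{\top}L=0.
\end{equation}

Local well-posedness in $H^s$, $s>\frac12$, is due to Angelopoulos \cite{A} for $E=0$ and to Kazeykina and Mu\~noz \cite{KM,KM2} for $E\ne0$. Adams and Gr\"unrock \cite{AG} reached $s>-\frac34$ for $E=0$, and Chapouto, Correia and Ramos \cite{CCR} reached $s>-1$ for all $E$. At zero energy, solutions with $-\Delta+v_0\ge0$ are global, by Music and Perry \cite{MP} and by Nachman, Perry and Tataru \cite{NPT}. Their large time behavior is studied in \cite{WZL}.

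Much less is known about singularities, since no conservation law is coercive. Taimanov and Tsarev \cite{TT} found explicit rational blow-up solutions of $NV_0$; see also \cite{Tai}. A variant from \cite{KM,KM2} is
\begin{equation}\label{example}
v=-2\Delta\log\big(1-24at+a(x^3+y^3)+|z|^4\big),\qquad a>0\text{ small}.
\end{equation}
Kazeykina and Mu\~noz \cite{KM2} proposed the scale invariant quantity $\int v$ as a measure of size, and asked which lumps should enter a resolution of solutions. Theorem \ref{main} gives an answer at the blow-up time.

The numerical study of Kazeykina and Klein \cite{KK} indicated that blow-up is the collapse of a travelling wave of $NV_0$, whatever the value of $E$, at a scale close to $\sqrt{T-t}$. Theorem \ref{generic} proves that this scenario is stable and generic, and it identifies the profile. (The self-similar rescaling of \eqref{example} discussed in \cite{KK} concerns the time $1/(24a)$. The first singularities of \eqref{example} occur earlier, at $z=-3a/4$ and $z=-3ia/4$, and have the form \eqref{simple}.)

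Theorem \ref{main} is the NV counterpart of the mass quantization conjectured by Merle and Rapha\"el for the critical Schr\"odinger equation \cite{MR}. It can also be compared with soliton resolution for the critical wave equation \cite{DJKM} and for the Calogero-Moser derivative Schr\"odinger equation \cite{KiKw}. In those problems a critical norm is conserved or assumed to be bounded. Here its local boundedness is part of the conclusion.

\subsection{Ideas of the proof}

We use Faddeev's solutions of $L\psi=0$ only for large values of the spectral parameter $\la$, where they always exist. They satisfy the $\db$-equation of Grinevich and Manakov \cite{GM}; see the survey \cite{Gr}. Replacing the small values of $\la$ by data on a large circle is an idea of R.~Novikov \cite{Nov}, developed in \cite{LNV}.

We record the data on the circle as a fixed subspace $\W$ of a Hilbert space, in the manner of Segal and Wilson \cite{SW}. The $\db$-equation defines a second subspace $\Lambda(t,z)$, which moves smoothly for all times. Both are isotropic for the bilinear form of the two-component BKP hierarchy \cite{Sh,CM}. The solution is singular where the two subspaces meet. Near such a point $v=-2\Delta\log\tau$ up to a smooth function, where $\tau$ is a finite Pfaffian of the kind produced by iterated Moutard transformations \cite{AN}. This first part adapts known structures to arbitrary data.

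The main work is to understand the first zero of $\tau$. We show that it has finite order, so that all the rescaled limits of $\tau$ are polynomials. These limits inherit the conservation law with density $vw$. This density has no sign in general, but it becomes coercive on polynomials that are homogeneous or depend on one variable. Together with the positivity of $\tau$ before time $T$, this forces every limit to be round. Finiteness and quantization follow. A bubble tree construction, as for harmonic maps \cite{Par}, then gives \eqref{resolution}, and a quantitative form of the same conservation law shows that the necks carry no mass. A semialgebraic length bound shows that time dependent profiles are rarely seen.

For Theorem \ref{generic} we perturb the data by high frequency wave packets aimed at the singularity, and we apply Sard's theorem.

\subsection{Organization of this paper}

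Section \ref{S2} treats the Faddeev solutions, Section \ref{S3} the two subspaces, and Section \ref{S4} the function $\tau$. In Section \ref{S5} we study the rescaled limits. Theorems \ref{main} and \ref{generic} are proved in Sections \ref{S6} and \ref{S7}.

\medskip

{\bf Notations.} We identify $\R^2$ with $\C$, and $\xi\cdot z$ is the Euclidean product. The Fourier transform is normalized by $f(z)=\int\hat f(\xi)e^{i\xi\cdot z}d\xi$. For $k\in\mathbb Z$ we put $\|F\|_k=\sup\langle\xi\rangle^k|F(\xi)|$. We set $\kappa=-E/4$ and, for $p=(t,z)$,
\[
e_p(\la)=\exp\Big(\la z+\frac{\kappa\bar z}\la+8t\Big(\la^3+\frac{\kappa^3}{\la^3}\Big)\Big),\qquad
[f,g]_\rho=\im\frac1{2\pi}\int_0^{2\pi}f(\rho e^{i\theta})g(-\rho e^{i\theta})\,d\theta .
\]

\section{Faddeev solutions for large spectral parameter}\label{S2}

\subsection{Construction and identities}

Let $\xi_\la=-2i(\bar\la-\kappa/\la)$, so that $\bar e_{(0,z)}/e_{(0,z)}=e^{i\xi_\la\cdot z}$. The operator $e_p^{-1}(-\Delta-E)e_p$ has the symbol
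\[
\sigma_\la(\xi)=|\xi|^2-2i\la\xi-2i\kappa\bar\xi/\la .
\]
This symbol and $\xi(\bar\xi-\bar\xi_\la)$ have the same real part, and their imaginary parts are in the ratio $(|\la|^2+\kappa)/(|\la|^2-\kappa)$. Hence, for $|\la|^2\ge1+2|\kappa|$,
\begin{equation}\label{symbol}
\frac1{|\sigma_\la(\xi)|}\lesssim\frac1{|\la|+|\xi|}\Big(\frac1{|\xi|}+\frac1{|\xi-\xi_\la|}\Big).
\end{equation}
For $v\in\X$ put $\mathcal T_\la F=\hat v*(F/\sigma_\la)$. By \eqref{symbol} and Peetre's inequality,
\begin{equation}\label{Tbound}
\|\mathcal T_\la F\|_{k+j}\lesssim_k|\la|^{j-1}\|\hat v\|_{|k|+4}\|F\|_k,\qquad k\in\mathbb Z,\quad j=0,1.
\end{equation}
So there is $R_0$, depending on $E$ and $\|\hat v\|_4$, such that for $|\la|\ge R_0$ the equation $F+\mathcal T_\la F=\hat v$ has a unique bounded solution, given by a Neumann series. The case $j=1$ of \eqref{Tbound} then bounds every $\|F\|_k$ uniformly in $\la$. Define
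\[
\hat\nu=-F/\sigma_\la,\qquad\psi(z,\la)=e_{(0,z)}(\la)\big(1+\nu(z,\la)\big),\qquad b(\la)=\pi F(\xi_\la).
\]
Then $L\psi=0$, and for every $k$
\begin{equation}\label{nubound}
\|\langle\xi\rangle^k\hat\nu\|_{L^1\cap L^{5/3}}+\|\nu\|_{W^{k,\infty}\cap L^{5/2}}\lesssim_k|\la|^{-1},\qquad|b(\la)|\lesssim_k|\la|^{-k}.
\end{equation}
These objects are analytic in $v$. They are continuous in $(v,E,\la)$, because $1/\sigma_\la$ is continuous in $L^{5/3}_{loc}$.

\begin{lem}\label{identities}
For $|\la|>R_0$ one has $b(-\la)=\overline{b(\la)}$, and $f=\psi(z,\cdot)$ solves
\begin{equation}\label{dbar}
\pd_{\bar\la}f=\frac{b(\la)}{\bar\la}\,\bar f .
\end{equation}
For all $z,z'$ and $\rho>R_0$,
\begin{equation}\label{bilinear}
[\psi(z,\cdot),\psi(z',\cdot)]_\rho=0.
\end{equation}
The derivative of $b$ with respect to $v$, in a Schwartz direction $q$, is
\begin{equation}\label{deltab}
\delta b(\la)=\frac1{4\pi}\int q(z)\,\overline{\psi(z,-\la)}\,\psi(z,\la)\,dxdy .
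\end{equation}
\end{lem}

\begin{proof}
These are identities between convergent power series in $v$ whose terms are continuous on $\X$. It is therefore enough to take $\la$ in a compact set and $v$ a small multiple of a function in $C_c^\infty$.

Let $G_\la(z)=e_{(0,z)}(\la)(2\pi)^{-2}\int e^{i\xi\cdot z}\sigma_\la^{-1}d\xi$ be Faddeev's Green function. We use three classical facts \cite{Gr}:
\[
G_\la\text{ is real},\qquad G_\la(-z)=G_{-\la}(z),\qquad\pd_{\bar\la}G_\la(z)=-\frac{\bar e_{(0,z)}(\la)}{4\pi\bar\la}.
\]
They come from $\sigma_\la(\xi_\la-\xi)=\overline{\sigma_\la(\xi)}$, from $\sigma_{-\la}(-\xi)=\sigma_\la(\xi)$, and from the simple pole of $\la\mapsto1/\sigma_\la(\xi)$ at $\xi_\la=\xi$.

Write $e(\la)$ for the function $z\mapsto e_{(0,z)}(\la)$, and $G_\la$ also for the convolution operator. Then
\[
\psi=(I+G_\la v)^{-1}e(\la),\qquad4\pi b(\la)=\int\overline{e(-\la)}\,v(I+G_\la v)^{-1}e(\la).
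\]
Differentiating the first formula in $\bar\la$ gives \eqref{dbar}. Transposing the second gives the symmetry of $b$, and differentiating it in $v$ gives \eqref{deltab}.

Finally, the differential in $\la$ of $(I+G_\la v)^{-1}G_\la$ is $(I+G_\la v)^{-1}dG_\la(I+vG_\la)^{-1}$. Its kernel is
\[
-\frac1{2\pi}\re\Big(\psi(z,\la)\psi(z',-\la)\frac{d\la}\la\Big).
\]
The integral of this exact form over a circle vanishes, which is \eqref{bilinear}.
\end{proof}

\subsection{Time evolution}

Now let $v$ solve \eqref{NV} with $v_0\in\X$. All the derivatives of $vw$ are integrable, and the linear part of \eqref{NV} has a continuous imaginary symbol. By Duhamel's formula, $v\in C^1([0,T);\X)$. Given $t_1<T$, the construction above applies to all $v(t)$, $t\le t_1$, for $|\la|$ at least some $R_1$. We put $\psi(p,\la)=e_p(\la)(1+\nu(t,z,\la))$. The letter $b$ will always refer to $v_0$.

\begin{lem}\label{evolution}
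Let $0\le t\le t_1$ and $|\la|\ge R_1$.
\begin{enumerate}
\item A solution of $L\phi=0$, $\pd_t\phi=A\phi$ with $|\phi|\le Ce^{C|z|}$ that vanishes at $t=0$ is zero.
\item One has $\pd_t\psi=A\psi$, and $\psi(p,\cdot)$ solves \eqref{dbar}.
\end{enumerate}
\end{lem}

\begin{proof}
Interior elliptic estimates give $\sup e^{-C|z|}|A\phi|\lesssim\sup e^{-C|z|}|\phi|$. So item 1 follows from Gronwall's lemma.

The function $g=e_p^{-1}(\pd_t-A)\psi$ has an integrable Fourier transform, and $L(e_pg)=0$ by \eqref{triple}. Thus $\sigma_\la\hat g=-\hat v*\hat g$ is a bounded element of $\ker(I+\mathcal T_\la)$, and $g=0$. Since $L$ and $A$ are real, item 1 applies to $\pd_{\bar\la}\psi-b\bar\psi/\bar\la$ integrated against a test function of $\la$.
\end{proof}

\section{Two isotropic subspaces}\label{S3}

The purpose of this section is to represent the solution by objects that stay regular at time $T$. Fix $R>R_0$, large in terms of $E$ and finitely many seminorms of $v_0$. Let $\HH$ be the space of complex $L^2$ functions on $|\la|=R$, with the measure $d\theta/2\pi$, regarded as a \emph{real} Hilbert space.

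The form $[f,g]=[f,g]_R$ is symmetric, and it identifies $\HH$ with its dual. Orthogonality will refer to this form. A subspace is \emph{isotropic} if the form vanishes on it.

Let $H^2$ be the Hardy space of $\{|\la|>R\}\cup\{\infty\}$, and let $\Lambda^0=\{h\in H^2:h(\infty)\in i\R\}$. This space is isotropic. Let $\W^0$ be the closed real span of
\[
u_{n,c}=R^{-n}\big(c\la^n+\bar c(\kappa/\la)^n\big),\qquad(n,c)=(0,1)\quad\text{or}\quad n\ge1,\ c\in\{1,i\}.
\]
These functions form a Riesz basis of $\W^0$, and $\HH=\W^0\oplus\Lambda^0$, with constants uniform in $R$. Their finite combinations are the real polynomials in $\la+\kappa/\la$ and $i(\la-\kappa/\la)$. The exponent of $e_p$ is such a polynomial, so $e_p\W^0=\W^0$.

\subsection{The moving subspace}

Let $\F(p)$ be the real space of solutions $f$ of \eqref{dbar} in $|\la|>R$, with $L^2$ boundary values, such that $\mu=f/e_p$ has polynomial growth. Equivalently,
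\begin{equation}\label{mu}
\mu=h+\mathcal C(b_p\bar\mu),\qquad b_p=\frac{b\,\bar e_p}{\bar\la\,e_p},\qquad h\in\C[\la]+H^2,
\end{equation}
where $\mathcal C$ is the solid Cauchy transform over $|\la|>R$. Let $\Lambda(p)\subset\F(p)$ correspond to $h\in\Lambda^0$. It consists of those $f$ for which $f/e_p$ has a purely imaginary limit at infinity.

\begin{lem}\label{moving}
\begin{enumerate}
\item Equation \eqref{mu} has a unique solution for each $h$. On the circle, $\Lambda(p)=e_p(I+S'_p)\Lambda^0$, where $S'_p:H^2\to\HH$ is compact and $\|S'_p\|\lesssim1/R$. All the derivatives of $S'_p$ in $p$ are bounded.
\item Each $f\in\F(p)$ has an asymptotic expansion $f/e_p\sim\tilde f=\sum_nf^{(n)}\la^{-n}$, and $\tilde f\ne0$ if $f\neq0$. For a smooth family the expansion can be differentiated in $p$, and the derivatives of $f$ belong to $\F(p)$.
\item For $f\in\F(p)$ and $g\in\F(p')$, the number $[f,g]_\rho$ does not depend on $\rho\ge R$. If $p=p'$, then
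\begin{equation}\label{residue}
[f,g]=\im\big(\text{constant term of }\tilde f(\la)\tilde g(-\la)\big).
\end{equation}
In particular, $\Lambda(p)$ is isotropic.
\end{enumerate}
\end{lem}

\begin{proof}
For $h\in H^2$ we have $|h|\lesssim\|h\|(1-R/|\la|)^{-1/2}$, and the $L^2$ means of $h$ on circles are at most $\|h\|$. Thus $\||\la|^kb_ph\|_{L^1\cap L^3}\lesssim_k\|h\|/R$. The operator $\mathcal C$ maps $L^1\cap L^3$ into H\"older continuous functions vanishing at infinity. So a Neumann series gives $\mu-h$ in this class, and the map $S'_p:h\mapsto\mu-h$ is compact. Polynomials $h$ and derivatives in $p$ only cost powers of $|\la|$. This proves item 1.

Expanding the Cauchy kernel gives the series $\tilde f$. By the similarity principle for generalized analytic functions, $\mu\exp(-\mathcal C(b_p\bar\mu/\mu))$ is holomorphic. The exponential factor is bounded above and below, so a nonzero $\mu$ has finite order at infinity. The last assertion of item 2 holds because \eqref{dbar} does not depend on $p$.

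For item 3, the symmetry of $b$ gives
\begin{equation}\label{stokes}
\la^{-1}\pd_{\bar\la}\big(f(\la)g(-\la)\big)=2|\la|^{-2}\re\big(b(\la)\overline{f(\la)}g(-\la)\big)\in\R .
\end{equation}
Apply the Stokes formula, and then let $\rho\to\infty$.
\end{proof}

\subsection{The fixed subspace}

Let $\W\subset\HH$ be the closed real span of the functions $\psi(0,z,\cdot)$, $z\in\C$. It is isotropic by \eqref{bilinear}.

\begin{lem}\label{fixed}
One has $\W^\perp=\W$. For every $z$, $\W=e_{(0,z)}(I+S_z)\W^0$, where $S_z:\W^0\to\HH$ is compact, $\|S_z\|\lesssim R^{-1/5}$, and $\|S_z\|\to0$ as $|z|\to\infty$.
\end{lem}

\begin{proof}
We recover the basis $u_{n,c}$ by averaging exponentials over annuli. Put $R_\pm=R\pm\kappa/R$ and
\[
j_n(\rho)=\frac1{2\pi}\int_{-\pi}^{\pi}\exp\big(R_+\rho\cos\theta+i(R_-\rho\sin\theta-n\theta)\big)d\theta .
\]
For $n\le R_-\rho\le n+1$ we have $j_n(\rho)\simeq e^{R_+\rho}/\sqrt{n+1}$. For large $n$ this is Laplace's method. For the remaining $n$ it holds because $j_n(\rho)-(R_-\rho)^n/n!\to0$ as $\kappa/R^2\to0$.

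Fix $0\le\chi\in C_c^\infty(0,1)$ with integral one. Let $\chi_n(\rho)=R_-\chi(R_-\rho-n)$, and define the real averages
\[
\ell_{n,c}(g)=\Big(\int\chi_nj_n\,d\rho\Big)^{-1}\frac1{2\pi}\iint\chi_n(\rho)\,2\re(ce^{-in\theta})\,g(\rho e^{i\theta})\,d\theta d\rho .
\]
Expanding the exponential gives $\ell_{n,c}(e_{(0,\cdot)}(\la))=u_{n,c}(\la)$. We set
\begin{equation}\label{Sz}
(S_zu_{n,c})(\la)=\ell_{n,c}\big(e_{(0,\cdot)}(\la)\,\nu(z+\cdot,\la)\big).
\end{equation}
Then $e_{(0,z)}(I+S_z)u_{n,c}=\ell_{n,c}(\psi(0,z+\cdot))\in\W$.

In \eqref{Sz}, the function $\nu$ is integrated against a kernel of size
\[
\chi_n(\rho)\langle R\rho\rangle^{1/2}\exp\big(-\tfrac12R\rho(1-\cos(\theta+\arg\la))\big),
\]
whose integral is bounded. By the Cauchy-Schwarz inequality,
\begin{equation}\label{HS}
\sum_{n,c}|S_zu_{n,c}(\la)|^2\lesssim R^2\int_{\R^2}\omega(\la\zeta)|\nu(z+\zeta,\la)|^2d\zeta,\qquad
\omega(\zeta)=\frac{\langle\zeta\rangle^{1/2}}{|\zeta|}e^{-(|\zeta|-\re\zeta)/2}.
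\end{equation}
Now $\omega\in L^1+L^5$. So the right side is $\lesssim\|\nu\|_{L^\infty}^2+R^{8/5}\|\nu\|^2_{L^{5/2}}\lesssim R^{-2/5}$, and it tends to zero as $|z|\to\infty$. Integrating in $\la$ gives the claims on $S_z$, in Hilbert-Schmidt norm.

Let $\widetilde\W=e_{(0,z)}(I+S_z)\W^0$. Since $S_z$ and $S'_{(0,z)}$ are small, $\HH=\widetilde\W\oplus\Lambda(0,z)$. An element of $\widetilde\W^\perp\cap\Lambda(0,z)$ is orthogonal to both summands, hence zero. So all the inclusions $\widetilde\W\subset\W\subset\W^\perp\subset\widetilde\W^\perp$ are equalities.
\end{proof}

\subsection{The singular set}

For $p=(t,z)$ we now have
\begin{equation}\label{frame}
e_p^{-1}\W=\big(I+e_{(t,0)}^{-1}S_ze_{(t,0)}\big)\W^0,\qquad e_p^{-1}\Lambda(p)=(I+S'_p)\Lambda^0 .
\end{equation}
Thus the sum map $\W\oplus\Lambda(p)\to\HH$ is Fredholm of index zero. It is invertible off the closed set
\[
\Sigma=\{p\in\R\times\C:\W\cap\Lambda(p)\ne0\}.
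\]
For $t$ bounded and $|z|$ large, the two spaces in \eqref{frame} are uniformly transversal. Hence $\Sigma$ is compact in every bounded closed time strip.

For $p\notin\Sigma$ there is a unique $\Psi(p)\in\W\cap\F(p)$ such that $\Psi/e_p$ has a limit with real part $1$ at infinity. Since $[\Psi,\Psi]=0$, the limit is $1$:
\[
\tilde\Psi=1+a_1(p)\la^{-1}+a_2(p)\la^{-2}+\cdots .
\]
The $a_j$ are smooth off $\Sigma$. All their derivatives are bounded for $t$ bounded and $|z|$ large. To see this near a point $p_1$, divide both subspaces by the fixed function $e_{p_1}$ and use Lemma \ref{moving}.

\begin{prop}\label{representation}
The set $\Sigma$ does not meet $\{0\le t<T\}$, and in this strip
\begin{gather}
v=4\db a_1,\qquad w=-12\pd a_1,\label{va}\\
\pd a_1\,\db a_1+\kappa\,\pd a_1=-\db\Big(a_3-a_1a_2+\tfrac13a_1^3+\pd\big(a_2-\tfrac12a_1^2\big)\Big).\label{law}
\end{gather}
If $T<\infty$, the compact set $\Sigma_T=\{z:(T,z)\in\Sigma\}$ is nonempty. Outside any neighborhood of it, $v(t)$ converges in every $H^k$ as $t\uparrow T$.
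\end{prop}

\begin{proof}
Let $p=(t,z)$ with $t\le t_1<T$, and take $R_1\ge R$. Let $f\ne0$ solve \eqref{dbar} for $|\la|\ge R_1$, with $f/e_p$ bounded, and assume
\begin{equation}\label{orth}
[f,\psi(t,z',\cdot)]_{R_1}=0\quad\text{for all }z'.
\end{equation}
We claim that $f/e_p$ has a nonzero real limit. Let $c\la^{-n}$ be the leading term of $\tilde f$. By \eqref{stokes}, the radius in \eqref{orth} is arbitrary. Apply $\pd_{x'}^n$ at $z'=z$ and let the radius tend to infinity. By \eqref{nubound} we get $\im c=0$. If $n\ge1$, then $\pd_{x'}^{n-1}\pd_{y'}$ also gives $\re c=0$, which is absurd. This proves the claim.

If $f\in\W\cap\F(p)$, then $[f,\psi(t',z',\cdot)]_{R_1}$ vanishes for $t'=0$. By Lemma \ref{evolution} it vanishes for $t'=t$. The claim therefore gives $\W\cap\Lambda(p)=0$. It also gives $\Psi(p)=\psi(p)$ for $|\la|\geq R_1$, because $\psi(p)$ satisfies \eqref{orth} by \eqref{bilinear}.

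Insert the expansion of $\Psi$ in $L\Psi=0$. With $a_0=1$ and $a_{-1}=0$,
\[
4\db a_{j+1}=(v-\Delta)a_j-4\kappa\pd a_{j-1}.
\]
The cases $j=0,1,2$ give $v=4\db a_1$ and \eqref{law}. The coefficient of $\la$ in $\pd_t\Psi=A\Psi$ gives $w=-12\pd a_1$.

Now assume $T<\infty$. Let $\chi$ be smooth, zero near $\Sigma_T$ and equal to $1$ near infinity. By \eqref{va}, all the derivatives of $v$ and $w$ are bounded on $[0,T)\times\operatorname{supp}\chi$. The functions $V=\chi v$ and $U=\chi w$ satisfy
\[
\pd_tV=8(\pd^3+\db^3)V+4\re\big(w\pd V+(v-E)\pd U\big)+g_1,\qquad\db U=-3\pd V+g_2,
\]
where $g_1,g_2$ stay in a bounded subset of $C_c^\infty$. Since $U,V\in L^2$, we have $\int g_2=0$, and $\|U\|_{H^k}\lesssim1+\|V\|_{H^k}$. The identity
\[
V\pd U=\pd(VU)+\tfrac16\db(U^2)-\tfrac13Ug_2
\]
also holds for the real spatial derivatives of $(V,U,g_2)$. It removes the loss of a derivative in the energy estimate, and we obtain $\frac d{dt}\|V\|_{H^k}^2\lesssim1+\|V\|_{H^k}^2$. So $V$ and $\pd_tV$ are bounded in every $H^k$, and $V$ converges. If $\Sigma_T$ were empty, we could take $\chi=1$ and continue the solution past $T$.
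\end{proof}

\section{The tau function near a singular point}\label{S4}

\subsection{Reduction to a finite matrix}

Let $p_0\in\Sigma$, and let $k_1,\dots,k_d$ be a basis of $\mathcal K=\W\cap\Lambda(p_0)$. Write $\W=\mathcal K\oplus\W_1$ with $\W_1$ closed. Since $\HH=\W\oplus\Lambda^0$, there are unique $k_j^*\in\Lambda^0\cap\W_1^\perp$ with $[k_i,k_j^*]=\delta_{ij}$. The space
\[
\W'=\W_1\oplus\operatorname{span}(k_1^*,\dots,k_d^*)
\]
is isotropic. An element of $\W'\cap\Lambda(p_0)$ is orthogonal to $\mathcal K$, so it lies in $\W_1$ and is zero. The index is unchanged. Hence $\HH=\W'\oplus\Lambda(p)$ for $p$ near $p_0$.

Let $f_j(p)\in\Lambda(p)$ be the projection of $k_j$ along $\W'$. Let $\Phi(p)$ be defined like $\Psi(p)$, with $\W'$ in place of $\W$, and write $\tilde\Phi=1+\varphi\la^{-1}+\cdots$. Put
\[
M_{ij}(p)=[k_i,f_j(p)],\qquad\alpha_i(p)=[k_i,\Phi(p)].
\]
All these objects are smooth in a full neighborhood of $p_0$. We call them a \emph{chart} at $p_0$. Modulo $\W_1$,
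\begin{equation}\label{mod}
f_j\equiv k_j+\sum_iM_{ij}k_i^*,\qquad\Phi\equiv\sum_i\alpha_ik_i^* .
\end{equation}
Since $[f_i,f_j]=0$, the real matrix $M$ is antisymmetric. Moreover $M(p_0)=0$, and $\W\cap\Lambda(p)$ is isomorphic to $\ker M(p)$. So the parity of $\dim(\W\cap\Lambda(p))$ is locally constant on $\R\times\C$, and $d$ is even. We define
\[
\tau=\Pf M .
\]
Its zero set is $\Sigma$. By \eqref{mod}, $\Psi=\Phi-\sum_j(M^{-1}\alpha)_jf_j$. Since $\tau M^{-1}$ is a polynomial in $M$, the function
\[
N=\tau\Psi\in\W\cap\F(p),\qquad\tilde N=\sum_{j\ge0}N_j\la^{-j},\qquad N_0=\tau,
\]
is smooth across $\Sigma$.

In the next lemma, a spatial derivative of order $l$ of $a_j$ has weight $j+l$, and $\kappa$ has weight $2$.

\begin{lem}\label{tau}
One has
\begin{equation}\label{moutard}
\pd M_{ij}=-i(\alpha_i\pd\alpha_j-\alpha_j\pd\alpha_i),\qquad a_1=\varphi-2\pd\tau/\tau .
\end{equation}
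In particular, for $t<T$ and up to functions that are smooth near $p_0$,
\begin{equation}\label{vtau}
v=-2\Delta\log|\tau|,\qquad w=24\pd^2\log|\tau| .
\end{equation}
Up to such a function, $\pd_t\tau/\tau$ is a universal polynomial of weight $3$ in $\kappa$ and the real and imaginary parts of the $a_j$ and their spatial derivatives.
\end{lem}

\begin{proof}
Since $f_i-k_i\in\W'$, we have $[k_i,g]=[f_i,g]$ for all $g\in\W'$. This applies to $\Phi$ and to the derivatives of $\Phi$ and $f_j$. These pairings can then be computed by \eqref{residue}.

Taking $g=\Phi$ gives $\tilde f_j=i\alpha_j+\beta_j\la^{-1}+\cdots$ for some $\beta_j$. Taking the $x$ and $y$ derivatives of $f_j$ and $\Phi$ gives
\[
\pd M_{ij}=\tfrac12(\alpha_i\beta_j-\alpha_j\beta_i),\qquad\beta_j=i\varphi\alpha_j-2i\pd\alpha_j .
\]
Hence $\pd\tau/\tau=\frac12\operatorname{tr}(M^{-1}\pd M)=\frac12\beta^{\top}M^{-1}\alpha$. Also $a_1=\varphi-\beta^{\top}M^{-1}\alpha$. This proves \eqref{moutard}.

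In the same way,
\[
\pd_tM_{ij}=8\im\sum_{k+l=3}(-1)^kf_i^{(k)}f_j^{(l)} .
\]
So $\pd_t\tau/\tau$ is a universal linear combination of terms $u'^{\top}M^{-1}u$. Here $u'$ and $u$ are real or imaginary parts of the vectors $(f_j^{(k)})_j$ and $(f_j^{(l)})_j$, with $k+l=3$.

Take $c\in\{1,i\}$, with $c=1$ if $l=0$. Let $\Phi_{c,l}\in\W'$ and $\Psi_{c,l}\in\W$ be the unique elements of $\F(p)$ whose series have the form $c\la^l+i\R+O(\la^{-1})$. By \eqref{mod},
\[
\Phi_{c,l}-\Psi_{c,l}=\sum_j(M^{-1}u)_jf_j,\qquad u_j=[f_j,\Phi_{c,l}]=(-1)^l\im(cf_j^{(l)}).
\]
Thus the terms above are, up to sign, real or imaginary parts of $\Phi_{c,l}^{(k)}-\Psi_{c,l}^{(k)}$. The first coefficient is smooth near $p_0$. The function $\Psi_{c,l}$ is obtained by triangular elimination from $\pd_x^n\Psi$ and $\pd_x^{n-1}\pd_y\Psi$, $n\le l$, which lie in $\W$ and have leading terms $\la^n$ and $i\la^n$. Hence $\Psi_{c,l}^{(k)}$ is a universal polynomial of weight $k+l=3$.
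\end{proof}

\subsection{Finite order of vanishing}

From now until the end of Section \ref{S6}, $T<\infty$ and $p_0=(T,z_0)$ with $z_0\in\Sigma_T$. Changing the sign of $k_1$ if necessary, we have $\tau>0$ for $t<T$. The next lemma is analogous to the nonvanishing of the KP tau function along the first flow \cite{SW}.

\begin{lem}\label{finite}
The function $\tau(T,\cdot)$ vanishes at $z_0$ to a finite order $D$.
\end{lem}

\begin{proof}
Call a smooth function of $z$ flat if its Taylor series at $z_0$ is zero. Suppose that $\tau(T,\cdot)$ is flat. Over the fraction field of the ring of formal power series, the Taylor series of $M(T,\cdot)$ is then a singular antisymmetric matrix of even size. Its kernel has dimension at least two. By Borel's theorem there is a smooth real vector $c(z)$, not flat, such that $Mc$ and $\alpha\cdot c$ are flat.

Let $f(z)=\sum c_j(z)f_j(T,z)$. By \eqref{mod}, $f$ differs from a $\W$-valued function by a flat one. So the pairing of any two derivatives of $f$ is flat.

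The coefficient $f^{(0)}=i\alpha\cdot c$ is flat. Not all the $f^{(n)}$ are flat, because a nonzero derivative of $f$ of lowest order at $z_0$ belongs to $\mathcal K$ and has a nonzero series. Let $n\ge1$ be the first index such that $f^{(n)}$ is not flat. By \eqref{residue}, up to flat functions,
\begin{equation}\label{square}
[\pd_x^nf,\pd_x^nf]=\im\,(f^{(n)})^2,\qquad[\pd_x^nf,\pd_x^{n-1}\pd_yf]=\re\,(f^{(n)})^2 .
\end{equation}
Thus $(f^{(n)})^2$ is flat, a contradiction.
\end{proof}

\section{Rescaled limits: auxiliary lemmas}\label{S5}

\subsection{Compactness}

We use rescaled variables $(s,\zeta)$, giving weight $3$ to $s$ and weight $1$ to $\zeta$ and $\bar\zeta$. Fix a Euclidean norm on the real polynomials of weighted degree at most $D$. For $p=(t,z)$ near $p_0$ and $\ve$ small, let $\Pi_{p,\ve}$ be the Taylor polynomial of this degree of $\tau(t+\ve^3s,z+\ve\zeta)$. By Lemma \ref{finite}, $\|\Pi_{p,\ve}\|\gtrsim\ve^D$. Therefore
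\begin{equation}\label{rescaled}
\tau_{p,\ve}(s,\zeta):=\frac{\tau(t+\ve^3s,z+\ve\zeta)}{\|\Pi_{p,\ve}\|}=\frac{\Pi_{p,\ve}}{\|\Pi_{p,\ve}\|}+O(\ve)\quad\text{in }C^\infty_{loc}.
\end{equation}

A \emph{frame} is a sequence $(p_n,\ve_n)\to(p_0,0)$ with $t_n\le T$. Let $\PP$ be the set of positive multiples of limits of $\tau_{p_n,\ve_n}$ along frames. Its elements are polynomials, nonnegative for $s\le0$. Each of them is also obtained from a frame with $t_n<T$. The set $\PP$ is stable under weighted dilations, translations in $\zeta$ and nonzero limits. Let $\PP_0=\{P(0,\cdot):P\in\PP\}$.

\begin{lem}\label{compact}
For $(p,\ve)$ near $(p_0,0)$ with $t\le T$, one has $\|\Pi_{p,\ve}(0,\cdot)\|\simeq\|\Pi_{p,\ve}\|$. Moreover there is a polynomial $Z_{p,\ve}(\zeta,\bar\zeta)$, of degree at most $3D$ and with bounded coefficients, such that $u=\tau_{p,\ve}(0,\cdot)$ satisfies
\begin{equation}\label{key}
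\pd^2\log u\;\pd\db\log u=\db\big(Z_{p,\ve}/u^3\big)+O(\ve)
\end{equation}
on bounded sets where $u$ is bounded below.
\end{lem}

\begin{proof}
Along a frame, consider all the functions $\ve_n^jN_j(t_n+\ve_n^3s,z_n+\ve_n\zeta)$ together. Divide them by the largest norm $c_n\gtrsim\ve_n^D$ of their Taylor polynomials of weighted degree $D-j$, $j\le D$. Each quotient is a bounded polynomial plus $O(\ve_n)$. A subsequence converges to polynomials $P_j$, not all zero, with $P_j=0$ for $j>D$. We claim that $P_0(0,\cdot)\not\equiv0$.

Write $P_j=s^k\check P_j$, with $k$ the largest exponent possible for all $j$ at once. The spatial derivatives of $N$ lie in $\W$, so their pairings vanish. By \eqref{residue}, each such relation is a finite quadratic identity between spatial derivatives of the $N_j$. It is invariant under scaling, with $\kappa$ replaced by $\ve_n^2\kappa$. So it holds, with $\kappa=0$, for the $P_j$ and then for the $\check P_j(0,\cdot)$. As in \eqref{square}, the first nonzero $\check P_j(0,\cdot)$ must have $j=0$.

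By Lemma \ref{tau}, $\pd_sP_0/P_0$ is a polynomial in the real and imaginary parts of the functions $P_j/P_0=\check P_j/\check P_0$ and their spatial derivatives. It is therefore regular at a point $(0,\zeta)$ where $\check P_0\ne0$. Since it equals $k/s+\pd_s\check P_0/\check P_0$, we get $k=0$. This proves the claim.

As the frame was arbitrary, $c_n\simeq\|\Pi_{p_n,\ve_n}\|\simeq\|\Pi_{p_n,\ve_n}(0,\cdot)\|$ with uniform constants. Now rescale \eqref{law}. On the left use $a_1=\varphi-2\pd\log\tau$, and on the right use $a_j=N_j/\tau$. This gives \eqref{key}.
\end{proof}

It follows that $0\notin\PP_0$, and that $\PP_0$ is stable under translations, dilations and nonzero limits. In particular, if $P\in\PP_0$, then its top homogeneous part and its lowest Taylor term at any point belong to $\PP_0$.

\subsection{All limits are round}

The first lemma excludes concentration along curves.

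\begin{lem}\label{oneD}
No element of $\PP_0$ is a nonconstant function of one linear coordinate.
\end{lem}

\begin{proof}
Let $(X,Y)$ be rotated coordinates.

\medskip
{\bf Step 1.} Suppose that $P=P(X)\in\PP_0$ has no real zero, and put $g=((\log P)'')^2$. In the limit, \eqref{key} gives
\[
g=(\pd_X+i\pd_Y)\sum_lg_l(X)Y^l,
\]
where the sum is finite and the $g_l$ are rational with no real pole. For $l\ge1$ we have $g_l'=-i(l+1)g_{l+1}$. By descending induction, $g_1$ is a polynomial. So $g=g_0'+ig_1$ has a rational primitive. Since $g$ is integrable, this primitive has the same finite limit at $\pm\infty$. Hence $\int g\,dX=0$, and $P$ is constant.

\medskip
{\bf Step 2.} If the lemma fails, Step 1 shows that $X^k\in\PP_0$ for some $k\ge1$. Take $k$ minimal; it is even. Let $u_n\to X^k$ be multiples of spatial rescalings of $\tau$ at times $t_n<T$, so that $u_n>0$.

For $|Y|\le1$, let $X_n(Y)$ be the zero of $\pd_X^{k-1}u_n(\cdot,Y)$ near the origin. Then $X_n\to0$ in $C^1$. Put
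\[
d_n(Y)=\max_{0\le j\le k-2}\big|\pd_X^ju_n(X_n(Y),Y)\big|^{1/(k-j)} .
\]
This function is positive because $u_n>0$, and it tends to zero uniformly. Let $A_n=(\max d_n)^{-1/2}$.

We make a standard point selection. Start at $Y=0$. As long as it is possible, move from $Y$ to a point $Y'$ with $|Y'-Y|\le A_nd_n(Y)$ and $d_n(Y')>2d_n(Y)$. The total displacement is at most $2/A_n$, and the process stops at some $Y_n$. With $\delta_n=d_n(Y_n)$, we have $d_n\le2\delta_n$ on $|Y-Y_n|\le A_n\delta_n$. Consider
\[
\tilde u_n(X,Y)=\delta_n^{-k}u_n\big(X_n(Y_n)+\delta_nX,\;Y_n+\delta_nY\big).
\]
Taylor's formula in $X$, about the curve $X_n$, gives $|\tilde u_n|\le C_k(1+|X|)^k$ on any compact set for large $n$. Along a subsequence,
\[
\tilde u_n(X,0)\to P(X)=X^k+\sum_{j\le k-2}c_jX^j,\qquad\max_j|j!\,c_j|=1 .
\]
So a subsequence of $\tilde u_n$ converges to an element of $\PP_0$. This polynomial is bounded in $Y$, hence equal to $P(X)$. By Step 1 it has a real zero. It is not a $k$-th power of a linear function, so this zero has order less than $k$. This contradicts the minimality of $k$.
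\end{proof}

\begin{lem}\label{angular}
Let $H=|\zeta|^ke^{h(\theta)}$ be a homogeneous polynomial, with $k\le D$, $\theta=\arg\zeta$ and $|h|\le C$. Let $(p,\ve)$ be as in Lemma \ref{compact}. If $\tau_{p,\ve}(0,\cdot)=H+O(\eta)$ in $C^2$ on $1\le|\zeta|\le2$, with $\eta$ small, then
\[
\int_0^{2\pi}h''(\theta)^2d\theta\lesssim\eta+\ve .
\]
\end{lem}

\begin{proof}
We may replace $u$ by $H$ in \eqref{key}, at the cost of an error $O(\eta)$. Write $\zeta^3Z_{p,\ve}/H^3=\sum|\zeta|^lg_l(\theta)$, with $|l|\le3D+3$. Multiplying \eqref{key} by $\zeta^3\bar\zeta$, we get
\[
\frac{h''}4\Big(-\frac{h''}4-\frac k2+\frac{ih'}2\Big)=\frac12\sum_l|\zeta|^l(lg_l+ig_l')+O(\eta+\ve).
\]
Integration in $\theta$ gives
\[
-\frac1{16}\int h''^2\,d\theta=\sum_{l\ne0}C_l|\zeta|^l+O(\eta+\ve),\qquad1\le|\zeta|\le2 .
\]
The result follows from the linear independence of finitely many powers on $[1,2]$.
\end{proof}

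\begin{prop}\label{round}
Every element of $\PP_0$ is round. Moreover $D=2m$ for an integer $m\ge1$, and
\begin{equation}\label{tauT}
\tau(T,z)=c|z-z_0|^{2m}+O(|z-z_0|^{2m+1}),\qquad c>0 .
\end{equation}
\end{prop}

\begin{proof}
It suffices to show that a homogeneous $H\in\PP_0$ is a multiple of a power of $|\zeta|^2$. If $H$ vanished at some $\zeta\ne0$, its lowest Taylor term there would be a power of a linear form, contrary to Lemma \ref{oneD}. So $H=|\zeta|^ke^{h(\theta)}$. Lemma \ref{angular}, with $\eta,\ve\to0$, shows that $h$ is constant. Since $H$ is a polynomial, $k$ is even.
\end{proof}

\subsection{Scales of the nontrivial limits}

By \eqref{vtau}, for $P\in\PP$ the pair $(Q,W)=(-2\Delta\log|P|,24\pd^2\log|P|)$ solves $NV_0$ where $s<0$ and $P\ne0$. Being rational, it is a solution wherever $P\neq0$. Call $P$ \emph{trivial} if $Q\equiv0$, that is, if $P\Delta P=|\nabla P|^2$.

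For given $W$, the equation $NV_0$ is linear in $Q$. So if $Q(0,\cdot)=0$, all the $s$-derivatives of $Q$ vanish at $s=0$, and $P$ is trivial. By Proposition \ref{round}, \emph{every weighted homogeneous element of $\PP$ is trivial}.

\begin{lem}\label{scales}
If a frame has a nontrivial limit $P$, then
\[
|z_n-z_0|\lesssim(T-t_n)^{\frac13},\qquad\ve_n\lesssim(T-t_n)^{\frac13+\frac1{6m}} .
\]
All the time translates of $P$ belong to $\PP$, and $-2\Delta\log P(0,\cdot)$ is a rational profile.
\end{lem}

\begin{proof}
Let $P_*\in\PP$ be the Taylor term of $\tau$ at $p_0$ of lowest weight. Since $P_*(0,\cdot)\ne0$, its weight is $2m$ and $P_*(0,\zeta)=c|\zeta|^{2m}$. It is trivial. With $\varrho_n=(T-t_n)^{1/3}+|z_n-z_0|+\ve_n$, we have
\[
\varrho_n^{-2m}\tau(T+\varrho_n^3s,z_0+\varrho_n\zeta)=P_*+O(\varrho_n).
\]
The given frame is a further rescaling, by $\eta_n=\ve_n/\varrho_n$, about the bounded points
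\[
(s_n,\zeta_n)=\big((t_n-T)/\varrho_n^3,\ (z_n-z_0)/\varrho_n\big).
\]
The corresponding rescaling of $P_*$ has norm $\gtrsim\eta_n^{2m}$. If $\varrho_n=o(\eta_n^{2m})$ along a subsequence, then $P$ is a limit of trivial polynomials, hence trivial. Therefore $\eta_n^{2m}\lesssim\varrho_n$.

In particular $\eta_n\to0$. Since $P$ is not constant, every limit point of $(s_n,\zeta_n)$ is a zero of $P_*$. It satisfies $|s|^{1/3}+|\zeta|=1$, so $s\ne0$. Thus $\varrho_n\lesssim(T-t_n)^{1/3}$, and both bounds follow.

Finally, $\ve_n^3=o(T-t_n)$. So $(t_n+\ve_n^3s,z_n,\ve_n)$ is a frame for every $s\in\R$.
\end{proof}

\section{Resolution into lumps}\label{S6}

In this section we prove Theorem \ref{main}.

\subsection{The bubble tree}

\begin{lem}\label{tree}
Let $(t_n,z_n,\ve_n)$ be a frame with $t_n<T$ whose limit at $s=0$ is a multiple of $|\zeta|^{2l}$, $l\ge1$. Along a subsequence, $-2\Delta\log\tau(t_n,\cdot)$ is a finite sum of rescaled rational profiles, up to $o(1)$ in $L^1(B(z_n,\ve_n))$. Their total integral is $-8\pi l$. Their scales, and the distances from their centers to $z_n$, are $o(\ve_n)$. Their parameters are separated as in Theorem \ref{main}.
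\end{lem}

\begin{proof}
We argue by induction on $l$.

\medskip
{\bf Step 1. The outer profile.} Let $H_j[z]$ be the homogeneous Taylor term of degree $j$ of $\tau(t_n,\cdot)$ at $z$. On $\overline B(z_n,\ve_n)$ put
\[
d_n(z)=\max_{j<2l}\big(\|H_j[z]\|/\|H_{2l}[z]\|\big)^{1/(2l-j)}>0 .
\]
Let $\delta_n=d_n(z_n')$ be its minimum. The functions $d_n(z_n+\ve_n\zeta)/\ve_n$ converge uniformly to a function that vanishes only at $\zeta=0$. So $\delta_n$ and $z_n'-z_n$ are $o(\ve_n)$.

Along a subsequence, the frame $(t_n,z_n',\delta_n)$ has a limit. Its restriction $P$ to $s=0$ has degree $2l$. It has no zero $\zeta$ of order $2l$, since otherwise $d_n(z_n'+\delta_n\zeta)=o(\delta_n)$. So its zeros $\zeta_i$ have orders $2l_i<2l$. If $l=1$ there are none.

\medskip
{\bf Step 2. The neck.} Write $H_{2l}[z_n'](\zeta)=c_n|\zeta|^{2l}e^{h_n(\theta)}$, with $h_n\to0$. Let $A$ be large. On the neck $A\delta_n\le|\zeta|\le2\ve_n$, Taylor's formula gives $\tau(t_n,z_n'+\zeta)=H_{2l}[z_n'](\zeta)(1+g_n(\zeta))$, where
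\[
|\zeta|^j|\nabla^jg_n|\lesssim\frac{\delta_n}{|\zeta|}+o(1)\frac{|\zeta|}{\ve_n},\qquad j\le2 .
\]
Thus the integral of $|\Delta\log(1+g_n)|$ over the neck is $O(1/A)+o(1)$.

Put $\eta_n=(\delta_n/\ve_n)^{1/2}$. Lemma \ref{angular}, at the middle scale $(\delta_n\ve_n)^{1/2}\le\eta_n$, gives $\int h_n''^2\lesssim\eta_n$. Hence
\[
\int_{\rm neck}\big|\Delta\log H_{2l}[z_n']\big|\lesssim|\log\eta_n|\int|h_n''|\,d\theta\lesssim\eta_n^{1/2}|\log\eta_n|\to0 .
\]

{\bf Step 3. The inner profiles.} Let $A=A_n\to\infty$ slowly. Remove from $B(z_n',A_n\delta_n)$ the discs $B(z_n'+\delta_n\zeta_i,\delta_n/A_n)$. On the remaining set, $-2\Delta\log\tau(t_n,\cdot)$ differs from the rescaling of $Q=-2\Delta\log P$ by $o(1)$ in $L^1$. Outside this set the rescaling of $Q$ is $o(1)$ in $L^1$, because $Q$ is integrable.

If $A_n$ grows slowly enough, the frames $(t_n,z_n'+\delta_n\zeta_i,\delta_n/A_n)$ have limits proportional to $|\zeta|^{2l_i}$ at $s=0$. We apply the induction hypothesis to them. We discard $Q$ if it is zero; otherwise it is a rational profile by Lemma \ref{scales}. The total integral is $-8\pi l$ by \eqref{mass}. The separation of the parameters is clear from the construction.
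\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, items 1, 2, 3 and 5]
By \eqref{tauT}, each point of the compact set $\Sigma_T$ is isolated. So $\Sigma_T=\{z_1,\dots,z_J\}$. Let $m_j$ be the integer in \eqref{tauT} at $z_j$, and let $v^*$ be the limit from Proposition \ref{representation}. By \eqref{vtau} and \eqref{tauT}, $v^*=O(|z-z_j|^{-1})$. This is item 1.

Given $t_n\uparrow T$, let $\ve_n\to0$ slowly. Then $v(t_n)-v^*\to0$ in $L^1_{loc}$ outside the discs $B(z_j,\ve_n)$, and Lemma \ref{tree} applies in these discs with $l=m_j$. This is item 3. Since the sequence was arbitrary, item 2 follows.

The bounds on the parameters in item 5 are Lemma \ref{scales}. At least one profile sits at each $z_j$, because $m_j\ne0$. So every sequence of times has a subsequence along which $(T-t_n)^{\frac23+\frac1{3m_j}}\|v(t_n)\|_{L^\infty}$ is bounded below. This gives the last assertion of item 5.
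\end{proof}

\subsection{Stationarity at most times}

Let $\mathcal E=3s\pd_s+\zeta\cdot\nabla$ be the generator of the weighted dilations.

\begin{lem}\label{indep}
If $P\in\PP$ is nontrivial and depends on $s$, then $\pd_sP$, the two components of $\nabla P$, $\mathcal EP$ and $P$ are linearly independent.
\end{lem}

\begin{proof}
Suppose that $c_1\pd_sP+\xi\cdot\nabla P+c_2\mathcal EP+c_3P=0$. If $c_2\ne0$, a translate of $P$ is weighted homogeneous. It belongs to $\PP$ by Lemma \ref{scales}, so it is trivial, a contradiction. Thus $c_2=0$, and $c_3=0$ by comparing degrees.

If $c_1=0$, then $\xi=0$ by Lemma \ref{oneD}. If $c_1\neq0$, then $P(s,\zeta)=P(0,\zeta-s\xi/c_1)$, and $\xi\ne0$ because $P$ depends on $s$. Since $P(0,\cdot)$ is round and nonconstant, the part of $P$ of highest weight is a multiple of a positive power of $s$. It belongs to $\PP$ and vanishes at $s=0$, contrary to Lemma \ref{compact}.
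\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, item 4]
It is enough to treat one point $z_0\in\Sigma_T$. Let $P$ be as in Lemma \ref{indep}, with $\|P\|=1$. Let $\mathcal U$ be a ball about $P$ on which the five vectors are uniformly independent, and let $\mathcal U'$ be the open ball of half the radius. Let $\mathcal S_P$ be the open set of times $t<T$ near $T$ such that
\[
\Pi_{p,\ve}/\|\Pi_{p,\ve}\|\in\mathcal U'\quad\text{for some $z$ near $z_0$ and some }\ve<(T-t)^{\frac13+\frac1{12m}} .
\]
We claim that $|\mathcal S_P\cap(T-h,T)|=o(h)$.

Restrict first to $\ve\in[\eta/2,\eta]$, with $\eta$ small and dyadic. Put $\beta=1/(10m)$, and cover a neighborhood of $p_0$ by $O(\eta^{-3\beta})$ cubes of side $\eta^\beta$. On each cube replace $\tau$ by a Taylor polynomial, of degree depending only on $m$, which approximates it to $O(\eta^{D+1})$ in $C^D$. Let $\Gamma(t,z,\ve)$ be the normalized polynomial $\Pi/\|\Pi\|$ computed from this approximation. It differs from the true one by $O(\eta)$.

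The set $\{(t,z,\ve):\Gamma\in\mathcal U\}$ is semialgebraic, of bounded complexity. We use semialgebraic choice and the $C^1$ monotonicity theorem, which are uniform in families \cite{vdD}. They split the projection of this set on the $t$-axis into a bounded number of points and intervals. On each interval there is a $C^1$ section $(z(t),\ve(t))$ along which all the coordinates of $\Gamma$ are monotone. So the curve $t\mapsto\Gamma$ has bounded length. On the other hand, for some scalar $c(t)$,
\[
\frac{d\Gamma}{dt}=\ve^{-3}\big(\pd_s\Gamma+O(\eta)\big)+\frac{\dot z}\ve\cdot\big(\nabla\Gamma+O(\eta)\big)+\frac{\dot\ve}\ve\,\mathcal E\Gamma+c(t)\Gamma ,
\]
where the errors come from the truncation at weight $D$. By uniform independence, $\|d\Gamma/dt\|\gtrsim\eta^{-3}$. Hence each cube contributes a set of times of measure $O(\eta^3)$.

Summing over the cubes and over dyadic $\eta\lesssim h^{\frac13+\frac1{12m}}$, we get
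\[
|\mathcal S_P\cap(T-h,T)|\lesssim h^{(1-\beta)(1+\frac1{4m})}=o(h).
\]

Countably many balls $\mathcal U'$, with centers $P_i$, cover all such $P$. Choose $h_i>0$ so that $|\mathcal S_{P_i}\cap(T-h,T)|\le2^{-i}h$ for $h\le h_i$. Let $\mathcal G$ be the complement of $\bigcup_i\mathcal S_{P_i}\cap(T-h_i,T)$. It has density one at $T$. If a frame has a nontrivial limit that depends on $s$, then by Lemma \ref{scales} there is $i$ with $t_n\in\mathcal S_{P_i}$ for all large $n$. This is impossible when $t_n\in\mathcal G$.
\end{proof}

\section{Generic blow-up}\label{S7}

In this section we prove Theorem \ref{generic}. By Proposition \ref{representation}, the blow-up time is the first positive time that occurs in $\Sigma$.

\subsection{Dependence on the data}

The same $R$ can be used for all $(v_0,E)$ near a given pair. By Section \ref{S2} and \eqref{HS}, the operators $S_0$ and $S'_p$ are continuous in $(v_0,E)$ and smooth in $v_0$. Here $\W^0$ is identified with $\ell^2$ through its basis. The convergence $S_z\to0$ is also stable: $\|S_z\|$ is as small as we wish for large $|z|$ and nearby $(v_0,E)$.

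We transport $k_j$ and $\W_1$ by $I+S_0$. Every chart then extends to nearby data. The functions $M$ and $\alpha$, with all their derivatives in $p$, are continuous in $(v_0,E)$ and smooth in $v_0$. If finitely many charts cover $\Sigma\cap\{0\le t\le T_1\}$, they still do so for nearby data.

For a chart at $p_0\in\Sigma$, put $f_0=\Phi$ and $M_{i0}=-M_{0i}=\alpha_i$, $M_{00}=0$. Let $\mathcal A(p_0)$ be the space of matrices
\[
\big(\im\mathsf H(\tilde f_i(p_0),\tilde f_j(p_0))\big)_{0\le i,j\le d},
\]
where $\mathsf H$ runs over the Hermitian forms on the complex span of these series. Let $\delta$ denote the derivative with respect to $v_0$ in a real direction $q$ with $\hat q\in C_c^\infty$.

\begin{lem}\label{control}
Let $p_l=(t,z_l)$, $1\le l\le J$, be distinct points of $\Sigma$, with a chart at each. The range of $q\mapsto\big((\delta M_{ij}(p_l))_{i,j\ge0}\big)_l$ contains $\prod_l\mathcal A(p_l)$.
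\end{lem}

\begin{proof}
{\bf Step 1. A variation formula.} At the center of a chart we have $f_i=k_i$ for $i\ge1$, so $\delta M_{ij}=[\delta k_i,f_j]+[f_i,\delta f_j]$. The function $\delta f_j$ solves \eqref{dbar} with the source $\delta b\,\bar f_j/\bar\la$. The limit of $\delta f_j/e_p$ is imaginary, and so is that of $f_i/e_p$. By \eqref{stokes} and the Stokes formula,
\begin{equation}\label{variation}
\delta M_{ij}=-\frac1\pi\im\int_{|\la|>R}\delta b(\la)\,\overline{f_j(\la)}f_i(-\la)\,\frac{dA(\la)}{|\la|^2}+O(\|\delta S_0\|),
\end{equation}
where $dA$ is the area measure. The first term is antisymmetric in $(i,j)$, so \eqref{variation} also holds for $i=0$.

\medskip
{\bf Step 2. High frequency perturbations.} Suppose that $|\hat q|\lesssim1$ and that $\hat q$ is supported in the unit discs about $\pm\xi_{\la_0}$, with $|\la_0|$ large. By \eqref{deltab} and \eqref{nubound}, for every $k$,
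\begin{equation}\label{packet}
\delta b(\la)=\pi\hat q(\xi_\la)+O\Big(|\la|^{-1}\sum_\pm\langle\la\pm\la_0\rangle^{-k}\Big).
\end{equation}

We also have $\|\delta S_0\|=O(|\la_0|^{-k})$. Indeed, $\delta F=(I+\mathcal T_\la)^{-1}(\hat q+\hat q*\hat\nu)$. By \eqref{Tbound}, $\mathcal T_\la^k$ maps the norm $\|\cdot\|_{-k}$ to the norm $\|\cdot\|_0$. So $(I+\mathcal T_\la)^{-1}$ is bounded for $\|\cdot\|_{-k}$, and $\|\delta F\|_{-k}\lesssim|\la_0|^{-k}$. For $k\geq3$ and $|\la|=R$ this gives
\[
\|(1-\Delta)^{-k}\delta\nu\|_{L^\infty\cap L^{5/2}}\lesssim|\la_0|^{-k}.
\]
The kernels in \eqref{Sz} are smooth. Their derivatives obey the same bounds on the same annuli, with constants depending on $R$. So we may integrate by parts and use \eqref{HS}.

\medskip
{\bf Step 3. Duality.} Let $(c^l_{ij})$ be real antisymmetric matrices that annihilate the range. We show that, for each $l$, the formal series
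\begin{equation}\label{formal}
\sum_{i,j}c^l_{ij}\,\overline{\tilde f_j(p_l,\la)}\,\tilde f_i(p_l,-\la)
\end{equation}
in $\bar\la^{-1}$ and $\la^{-1}$ is zero. Then $\sum c^l_{ij}\mathsf H(\tilde f_i,\tilde f_j)=0$ for every $\mathsf H$, which proves the lemma.

Assume the contrary, and let $n$ be the lowest total degree that occurs in the series \eqref{formal}. Then
\[
\Theta(\la):=\sum_{l,i,j}c^l_{ij}\overline{f_j(p_l,\la)}f_i(p_l,-\la)=|\la|^{-n}\Theta_0(\la)+O(|\la|^{-n-1}),
\]
\[
\Theta_0=\frac{\bar e_{(t,0)}}{e_{(t,0)}}\sum_l\theta_l(\arg\la)\,e^{i\xi_\la\cdot z_l},
\]
where the trigonometric polynomials $\theta_l$ are not all zero. Also $\Theta(-\la)=-\overline{\Theta(\la)}$.

Let $\la_0\to\infty$ along a ray on which some $\theta_l\ne0$. Take a nonzero bump function $\chi\ge0$ in the unit disc. Near $\xi_{\la_0}$ set
\[
\hat q(\xi_\la)=i\chi(\xi_\la-\xi_{\la_0})\overline{\Theta_0(\la)},
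\]
and extend by $\hat q(-\xi)=\overline{\hat q(\xi)}$. From \eqref{variation} and Step 2,
\[
0=\sum_{l,i,j}c^l_{ij}\,\delta M_{ij}(p_l)=-2|\la_0|^{-n-2}\int\chi(\xi_\la-\xi_{\la_0})|\Theta_0|^2dA+O(|\la_0|^{-n-3}).
\]
The integral is bounded below, because the exponentials $e^{i\xi\cdot z_l}$ are linearly independent on a disc. This is a contradiction.
\end{proof}

The map $f\mapsto\tilde f$ is real linear and injective. A real subspace of dimension $n$ of a complex space has the form $\C^a\oplus\R^{n-2a}\subset\C^{n-a}$. The restrictions to it of the forms $\im\mathsf H$ fill a space of dimension $\binom n2-a(a-1)$. Applying this to $\mathcal K$ and to $\mathcal K\oplus\R\Phi$, we obtain three facts at the center of any chart.
\begin{enumerate}
\item[(a)] The Pfaffian of $(\delta M_{ij})_{i,j\ge1}$ takes both signs. (Use the forms $\pm dx\wedge dy$ on the complex factors and any symplectic form on $\R^{d-2a}$.)
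\item[(b)] If $d\ge4$, the map $q\mapsto(\delta M_{ij})_{i,j\ge1}$ has rank at least $d^2/4\ge4$.
\item[(c)] If $d=2$, the map $q\mapsto(\delta\tau,\delta\alpha_1,\delta\alpha_2)$ is onto $\R^3$.
\end{enumerate}

\subsection{Simple points}

Call $p_0=(T,z_0)\in\Sigma$ \emph{simple} if, in some chart with $d=2$ containing it, it is a nondegenerate zero of the map $(\tau,\alpha_1,\alpha_2):\R^3\to\R^3$.

\begin{lem}\label{simplelem}
In a chart with $d=2$, the vector $\alpha$ vanishes at every point $p_0=(T,z_0)$ of $\Sigma$. If $p_0$ is simple, then \eqref{simple} and \eqref{final} hold at $z_0$.
\end{lem}

\begin{proof}
Suppose that $\alpha(p_0)\ne0$, and let $\vartheta=\arg(\alpha_1+i\alpha_2)$. By \eqref{moutard}, $\pd\tau=-i|\alpha|^2\pd\vartheta$, so $\operatorname{div}(|\alpha|^{-2}\nabla\tau)=0$. But $\tau(T,\cdot)$ has a strict extremum at $z_0$. This contradicts the maximum principle.

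Take $z_0=0$. Since $\alpha(p_0)=0$, \eqref{moutard} gives $\tau(T,z)=-\frac12\det(\nabla\alpha(p_0))|z|^2+O(|z|^3)$. The Jacobian of $(\tau,\alpha)$ at $p_0$ is $\pd_t\tau\cdot\det\nabla\alpha$. So at a simple point, after dividing $\tau$ by a constant,
\begin{equation}\label{normal}
\tau=|z|^2+c(T-t)+\re(\gamma z^3+\gamma'z^2\bar z)+O\big(|z|^4+|T-t||z|+|T-t|^2\big).
\end{equation}
Here $c>0$, because $\tau$ has no zero for $t<T$. Put $\varrho^2=|z|^2+c(T-t)$. Then $\nabla^j(\tau-\varrho^2)=O(\varrho^{3-j})$ for $j\le2$, and \eqref{simple} follows from \eqref{vtau}.

At $t=T$, \eqref{normal} gives $v^*=16\re(\gamma z/\bar z^2)+O(1)$ and $w=-24z^{-2}+O(|z|^{-1})$. These expansions can be differentiated. Compare the terms of degree $-4$ in \eqref{NV} at $t=T$. The left side gives $8c|z|^{-4}$, and the right side gives $768\re\gamma\,|z|^{-4}$. Hence $c=96\re\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}

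Let $\mathcal O$ be the set of $v_0\in\mathcal B$ for which $\Sigma$ has exactly one point at time $T$, and this point is simple. By Lemma \ref{simplelem}, it remains to show that $\mathcal O$ is open, dense in $\mathcal B$ and nonempty.

\medskip
{\bf Step 1. Stability.} Near a simple point, with the normalization \eqref{normal}, $\tau$ is strictly decreasing in $t$ and strictly convex in $z$. This persists for nearby $(v_0,E)$. So does the nondegenerate zero of $(\tau,\alpha)$, at which $\nabla\tau=0$ by \eqref{moutard}. This zero is therefore the only earliest zero of $\tau$ in the neighborhood. Hence membership in $\mathcal O$ is an open condition on $(v_0,E)$.

\medskip
Now let $v_0\in\mathcal B$. We make finitely many arbitrarily small perturbations.

\medskip
{\bf Step 2. Making blow-up robust.} Take a chart at $p_0=(T,z_0)\in\Sigma$, with $\tau>0$ for $t<T$. By (a), choose $q$ with $\Pf(\delta M)<0$. For the data $v_0+\eta q$, with $\eta>0$ small,
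\[
\tau(p_0)=\eta^{d/2}\Pf(\delta M)+O(\eta^{d/2+1})<0 ,
\]
while $\tau$ stays positive at a fixed earlier point. So these data, and all nearby ones, blow up before $T_1:=T$.

\medskip
{\bf Step 3. Reduction to $d=2$.} Cover the compact set $\Sigma\cap\{0\le t\le T_1\}$ by finitely many charts. Take them so small that (b) or (c) holds throughout each chart, for nearby data, with $q$ in a fixed finite dimensional space $\mathcal Q$.

In a chart with $d\ge4$, the set $\{(q,p):M=0\}$ lies in a submanifold of codimension $4$ of $\mathcal Q\times\R^3$. Its projection on $\mathcal Q$ has measure zero. So almost every small $q$ lowers the maximum of $\dim(\W\cap\Lambda(p))$ over $0\le t\le T_1$, as long as this maximum is at least $4$. After finitely many repetitions it equals $2$.

\medskip
{\bf Step 4. Making all the first points simple.} Take a cover as in Step 3, now with $d=2$ in every chart. By (c) and Sard's theorem, for almost every small $q$ all the zeros of $(\tau,\alpha)$ in these charts are nondegenerate. By Lemma \ref{simplelem}, all the singular points $p_1,\dots,p_J$ at the new blow-up time are simple.

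\medskip
{\bf Step 5. Separating the times.} By Step 1 these points move smoothly with the data, and the blow-up time is the smallest of their times $t_l$. We have $\delta t_l=-\delta\tau(p_l)/\pd_t\tau(p_l)$. By Lemma \ref{control} and (c), these $J$ numbers can be prescribed. Choose $\delta t_1<\delta t_l$ for all $l\ge2$. The perturbed data belong to $\mathcal O$. This proves density.

\medskip
{\bf Step 6. Existence.} For $E=0$, the solution \eqref{example} has data in $\X$ and blows up. So $\mathcal O\ne\emptyset$ by density. By Step 1 the same holds for small $|E|$. The scaling $v\mapsto r^2v(r^3t,rz)$ replaces $E$ by $r^2E$. Hence $\mathcal B$, and therefore $\mathcal O$, is nonempty for every $E$. \qed

\end{document}
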